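\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\renewcommand{\S}{\mathbf S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newenvironment{stat}[1]{\par\bigskip\noindent{\scshape #1:}\enskip\itshape}{\par\bigskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\itshape #1.}\enskip}{\hfill$\Box$\par\bigskip}

\title{\bf A short topological proof of Bramham's approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}\enskip Bramham showed that smooth irrational pseudo-rotations of the disk are uniform limits of periodic diffeomorphisms. Le Calvez reached the same conclusion in class $C^1$, under a hypothesis on the boundary circle. We give a short proof of both theorems by classical surface topology. A small perturbation creates an almost dense family of periodic orbits whose mapping class has finite order, and a periodic representative of this class, suitably placed, is close to the given map. The boundary hypothesis is not needed, and an appendix removes differentiability as well.

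\section*{0. Introduction}

Let $\D$ be the closed unit disk and $\S$ its boundary. An area preserving homeomorphism $f$ of $\D$ whose only periodic point is the fixed point $0$ is called an {\it irrational pseudo-rotation}. Since $f$ has no periodic point on $\S$, it preserves the orientation, and the rotation number $\alpha+\Z$ of $f|_\S$ is irrational. The examples of Anosov and Katok \cite{AK} are built as limits of periodic maps. Bramham \cite{Br} obtained a converse by means of foliations by pseudoholomorphic curves:

\begin{stat}{Theorem 1}
An irrational pseudo-rotation of class $C^\infty$ can be uniformly approximated by periodic $C^\infty$ diffeomorphisms.
\end{stat}

Le Calvez \cite{Lec1} replaced these curves by the gradient lines of a generating function. He constructed an invariant disk of the gradient flow from a dominated structure, and deduced:

\begin{stat}{Theorem 1'}
The same conclusion holds for an irrational pseudo-rotation $f$ of class $C^1$, provided that $f|_\S$ is $C^1$ conjugate to a rotation.
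\end{stat}

These are the only proofs known to us. We will prove the following statement. It contains both theorems, since $|q\alpha-p|$ can be made arbitrarily small.

\begin{stat}{Theorem 2}
Let $f$ be an irrational pseudo-rotation of class $C^1$, with rotation number $\alpha+\Z$. For every $\e>0$ there is $\eta>0$ with the following property. If the integers $p$ and $q\geq1$ satisfy $|q\alpha-p|<\eta$, there is a $C^\infty$ diffeomorphism $g$ of $\D$ such that
$$g(0)=0,\qquad g^q=\Id,\qquad \sup_{z\in\D}|g(z)-f(z)|\leq\e .$$
\end{stat}

Removing the boundary hypothesis enlarges the class of maps, because $f|_\S$ may be a Denjoy counterexample (see \cite{WY}). As in \cite{Br} and \cite{Lec1}, the map $g$ is not claimed to preserve the area.

\medskip
The earlier proofs produce a whole disk of closed pseudo-orbits. The point of the present one is that finitely many are enough. Fix small disjoint disks spread over $\D$. If $|q\alpha-p|$ is less than their areas, an orbit of rotation number $p/q$ can be closed in each of them (Section 1). We perform these closings gradually, with one parameter per disk, and go as far as possible without creating such an orbit. At an extremal parameter, every disk is visited by one (Section 2). The main proposition says that the mapping class defined by these orbits has finite order. It implies Theorem 2: the class contains an isometry of a hyperbolic metric, and this isometry is close to $f$ once the edges of a fine grid have been made geodesic (Section 3). The main proposition holds because the new orbits have only just appeared. For nearby parameters they are not closed, and their strands can be slid away from each other in the universal cover (Sections 4 and 5). The Appendix, which is not needed for Theorem 2, extends the result to homeomorphisms.

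\medskip
No result of \cite{Br} or \cite{Lec1} is used. We rely on Franks' lemma, the Poincar\'e--Birkhoff theorem, the description of periodic braids as rotations, and textbook facts about isotopies and geodesics. Each is stated where it is needed. Several ideas have antecedents. Lemma 1 is a variant of the bound on the area of free disks due to Avila, Fayad, Le Calvez, Xu and Zhang \cite[Lemma 3.1]{AFLXZ}, who used it to simplify Bramham's rigidity theorem. Boyland's theorem on monotone orbits \cite{Bo} suggests that the first periodic orbits to appear should have a finite order type. Our extremal choice is in the spirit of Sauzet's maximal free decompositions \cite{Sa}. Translation arcs and geodesic representatives are the basic tools of Handel's homotopy Brouwer theory \cite{H}. Unlinked sets of fixed points already play a role in \cite{Lec1}, and enlarging them one point at a time, as in Section 5, is standard (see \cite{BeCrLer}).

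\section*{1. Lifts of a pseudo-rotation}

We use the covering map
$$\Pi:\widetilde\D=\R\times(0,1]\to\D\setminus\{0\},\qquad(\theta,u)\mapsto\sqrt u\,e^{2i\pi\theta}.$$
We write $T(\theta,u)=(\theta+1,u)$, denote by $\theta(z)$ the first coordinate of $z$, and set $V=\R\times(0,1)$, which is a topological plane. The area of $\D$ is normalized to $1$, so that it lifts to the Lebesgue measure. A point of $\Pi^{-1}(X)$ is said to lie {\it above} $X$. A set is {\it free} for a map if it is disjoint from its image.

\begin{stat}{Franks' lemma {\rm\cite[Proposition 1.3]{Fr1}}}
Let $\Phi$ be an orientation preserving homeomorphism of the plane without fixed point. There is no family $(U_i)_{i\in\Z/m\Z}$, $m\geq1$, of pairwise disjoint free open disks such that each $U_i$ has a positive iterate meeting $U_{i+1}$. In particular $\Phi$ has no periodic point.
\end{stat}

Let $\mathcal L$ be the group of lifts to $\widetilde\D$ of the $C^1$ diffeomorphisms of $\D$ that fix $0$ and preserve area and orientation. The action of the derivative at $0$ on half-lines extends every $\Phi\in\mathcal L$ to an area preserving homeomorphism of $\R\times[0,1]$ commuting with $T$. Its {\it rotation set} $\rho(\Phi)$ consists of the limits of sequences
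$$\frac{\theta(\Phi^{n_k}(z_k))-\theta(z_k)}{n_k},\qquad n_k\to+\infty .$$
It is a compact interval whose ends are rotation numbers of orbits \cite[Section 2.2]{BeCrLerP}.

\begin{stat}{Poincar\'e--Birkhoff theorem {\rm(in Franks' form \cite{Fr1}, \cite{Fr2})}}
If a rational number $a/b$ belongs to $\rho(\Phi)$, then $\Phi^b\circ T^{-a}$ has a fixed point in $\R\times[0,1]$.
\end{stat}

Let $f$ be a $C^1$ irrational pseudo-rotation and $F\in\mathcal L$ a lift. A fixed point of $F^b\circ T^{-a}$ must lie on the line $u=0$, and then $a/b$ is the rotation number of $F$ on that line. So the interval $\rho(F)$ contains at most one rational number. It is therefore reduced to the rotation number $\alpha$ of $F$ on the line $u=1$. Given integers $p$ and $q\geq1$, we set
$$G=F^q\circ T^{-p}.$$
Uniformly on $\R\times[0,1]$, we have
\begin{equation}\label{drift}
\theta(G^k(z))-\theta(z)=k(q\alpha-p)+o(k).
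\end{equation}
In particular $G$ has no fixed point in the closed strip.

\begin{stat}{Lemma 1}
Let $B$ be an open round disk with closure in $\D\setminus\{0\}$ and area larger than $|q\alpha-p|$, and let $\widetilde B$ be a lift of $B$. Then $G^k(\widetilde B)$ meets $\widetilde B$ for some $k\geq1$.
\end{stat}

\begin{pf}
By (\ref{drift}), the $n$ sets $\widetilde B,\dots,G^{n-1}(\widetilde B)$ lie in a rectangle of area $n|q\alpha-p|+o(n)$. For $n$ large, two of them must meet.
\end{pf}

\begin{stat}{Lemma 2}
Suppose that $\Phi\in\mathcal L$ has no fixed point in $\widetilde\D$ and agrees with $G$ above a neighborhood of $\{0\}\cup\S$. Then for every compact set $K\subset\widetilde\D$, we have $\Phi^k(K)\cap K=\emptyset$ for all large $k$.
\end{stat}

\begin{pf}
Otherwise $0\in\rho(\Phi)$, so $\Phi$ has a fixed point in the closed strip. This point lies on the line $u=0$, where $\Phi=G$, a contradiction.
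\end{pf}

Differentiability will play no further role.

\section*{2. A family of perturbations and an extremal parameter}

Let $B_1,\dots,B_N$ be pairwise disjoint open round disks, with closures in $\D\setminus(\{0\}\cup\S)$ and areas larger than $|q\alpha-p|$. Choose lifts $\widetilde B_i$. By Lemma 1 there are integers $k_i\geq1$ such that the open sets $\widetilde B_i\cap G^{-k_i}(\widetilde B_i)$ are not empty. Pick a point $\widetilde z_i$ in each, so that the points $z_i=\Pi(\widetilde z_i)$ lie on distinct orbits of $f$. The points
$$f^n(z_i),\qquad1\leq i\leq N,\quad0\leq n\leq qk_i,$$
are then all distinct. Choose a closed topological disk $D_i\subset B_i$ that has $z_i$ and $f^{qk_i}(z_i)$ in its interior and contains no other point of this list. Choose a path $(h_i^s)_{s\geq0}$ of area preserving diffeomorphisms supported in $D_i$, such that $h_i^0=\Id$ and $h_i^s(f^{qk_i}(z_i))=z_i$ for all $s\geq1$.

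For $t=(t_1,\dots,t_N)\in[0,+\infty)^N$, define
$$f_t=h_1^{t_1}\circ\dots\circ h_N^{t_N}\circ f .$$
Let $F_t$ be the lift of $f_t$ that depends continuously on $t$ and satisfies $F_0=F$. Set
$$G_t=F_t^q\circ T^{-p},\qquad\Omega=\{t\mid G_t\text{ has no fixed point}\}.$$
Note that $0\in\Omega$, and that Lemma 2 applies to $G_t$ for every $t\in\Omega$.

\begin{stat}{Proposition 1}
There is a parameter $\tau$ in the closure $\overline\Omega$ such that $G_\tau$ has a fixed point above each $D_i$.
\end{stat}

\begin{pf}
If $t_i\geq1$, then $G_t^{k_i}(\widetilde z_i)=\widetilde z_i$ whatever the other coordinates of $t$ are, so $G_t$ has a fixed point by Franks' lemma. Hence $\Omega$ is bounded. Let $\tau$ be a point of $\overline\Omega$ at which $t_1+\dots+t_N$ is maximal.

Suppose that $G_\tau$ has no fixed point above some $D_i$. As $D_i$ is compact, there is $\mu>0$ such that the same is true of $G_t$ whenever $\|t-\tau\|\leq2\mu$. Take $t\in\Omega$ with $\|t-\tau\|\leq\mu$, and put $t'=t+\mu e_i$, where $e_i$ is the $i$-th basis vector. We claim that $t'\in\Omega$. Indeed, if $G_{t'}$ fixes a point $z$, it fixes the whole $F_{t'}$-orbit of $z$, so this orbit has no point above $D_i$. Then $F_t$ and $F_{t'}$ agree along the orbit, and $G_t(z)=z$, which is impossible.

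Letting $t$ tend to $\tau$ in $\Omega$, we get $\tau+\mu e_i\in\overline\Omega$. This contradicts the choice of $\tau$.
\end{pf}

Choose a fixed point of $G_\tau$ above each $D_i$, and let $P$ be the union of $\{0\}$ and of the $f_\tau$-orbits of their projections. It is a finite $f_\tau$-invariant subset of $\D\setminus\S$ that meets every $B_i$, and $G_\tau$ fixes every point above $P$.

\section*{3. The main proposition and the approximation theorem}

An isotopy of $\D$ is {\it relative to} $P$ if it is stationary on $P$. It is allowed to move the points of $\S$. The following result will be proved in Section 5.

\begin{stat}{Proposition 2}
The map $f_\tau^q$ is isotopic to the identity relative to $P$.
\end{stat}

To deduce Theorem 2 we need two classical facts. They hold for every finite set $P\subset\D\setminus\S$ with at least two points.

\medskip
\noindent{\bf Periodic classes} (Nielsen \cite{N} and Ker\'ekj\'art\'o \cite{CoK}; see also \cite[Section 7.1]{FaM}). Let $\phi$ be an orientation preserving homeomorphism of $\D$ such that $\phi(P)=P$ and $\phi^q$ is isotopic to the identity relative to $P$. Then $\phi$ is isotopic relative to $P$ to a map $\kappa\circ R\circ\kappa^{-1}$, where $\kappa$ is a homeomorphism of $\D$ and $R$ is a rotation with $R^q=\Id$.

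\medskip
\noindent{\bf Geodesic arcs} (see \cite[Section 1.2 and Lemma 2.9]{FaM}). Give $\D\setminus P$ a complete hyperbolic structure of finite area with geodesic boundary. Consider the simple arcs that join a point of $P$ to another point of $P\cup\S$ and otherwise avoid $P\cup\S$. Each is isotopic, relative to $P$, to a unique {\it geodesic arc}, meaning a geodesic that is orthogonal to $\S$ if it ends there. If finitely many such arcs are pairwise non-isotopic and meet only in $P$, a single isotopy of $\D$ relative to $P$ carries them all onto their geodesic arcs.

\bigskip
\begin{pf}[Proof of Theorem 2]
We may assume $\e<1/2$. Choose $\delta\in(0,\e/3)$ such that $f$ sends sets of diameter at most $\delta$ to sets of diameter at most $\e/3$.

Cut $\D$ into closed {\it cells} of diameter less than $\delta/2$ by concentric circles and at least three radii. The {\it vertices} are the corners of cells that are not on $\S$, and the {\it edges} are the closed sides of cells that are not contained in $\S$. Surround the vertices other than $0$ by pairwise disjoint round disks $B_i$, of diameter less than $\delta/4$ and with closures in $\D\setminus(\{0\}\cup\S)$. Let $\eta$ be the least of their areas.

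Suppose that $|q\alpha-p|<\eta$. Section 2 provides a map $\phi=f_\tau$, with $|\phi-f|\leq\delta$, and an invariant set $P$. Move the grid by a homeomorphism supported in the $B_i$, so that every vertex belongs to $P$. Then push the edges slightly off the other points of $P$. The cells still have diameter less than $\delta$. The edges are pairwise non-isotopic, since they have different sets of ends in $P$.

By Proposition 2, $\phi$ is isotopic relative to $P$ to a map $g=\kappa\circ R\circ\kappa^{-1}$ with $R^q=\Id$. In particular $g=\phi$ on $P$. Remove from the Riemann sphere the set $\kappa^{-1}(P)$ and its mirror image in $\S$. The Poincar\'e metric of the remaining surface is invariant under $R$, and $\S$ is a geodesic. Transporting this metric by $\kappa$, we get a hyperbolic structure on $\D\setminus P$ for which $g$ is an isometry. Some homeomorphism $\psi$, isotopic to the identity relative to $P$, carries all edges onto geodesic arcs. Replacing $\kappa$ by $\psi^{-1}\circ\kappa$, and changing $g$ and the structure accordingly, we may assume that the edges are themselves geodesic arcs.

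For every edge $e$, the geodesic arc isotopic to $\phi(e)$ is now $g(e)$. Disjoint arcs have disjoint geodesic arcs, so for any two edges $e$ and $e'$,
\begin{equation}\label{tight}
g(e)\cap e'\neq\emptyset\ \Longrightarrow\ \phi(e)\cap e'\neq\emptyset .
\end{equation}
It follows that every cell that meets $g(e)$ also meets $\phi(e)$. Indeed, either $g(e)$ meets an edge of this cell and (\ref{tight}) applies, or $g(e)$ lies in the cell, which then contains $g(v)=\phi(v)$ for a vertex $v$ of $e$. Thus every point of $g(e)$ is within $\delta$ of $\phi(e)$.

Let $z\in\D$, let $C$ be a cell containing $z$, and let $\Delta$ be the closed Euclidean ball of center $f(z)$ and radius $\e$. The set $\phi(C)$ lies within $2\e/3$ of $f(z)$. Hence $\Delta$ contains $g(e)$ for every edge $e$ of $C$, that is, it contains the frontier of $g(C)$ in $\D$. The connected set $\D\setminus\Delta$ is therefore contained in $g(C)$ or disjoint from it. It contains a point $x\in P$, because $P$ has diameter at least $2-2\delta>2\e$. As $x\notin\phi(C)$ and $g^{-1}(x)=\phi^{-1}(x)$, we have $x\notin g(C)$. So $g(C)\subset\Delta$, and
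$$|g(z)-f(z)|\leq\e .$$

Finally, every homeomorphism of $\D$ is a uniform limit of $C^\infty$ diffeomorphisms \cite{M}. Approximate $\kappa$ by diffeomorphisms $\kappa_n$ sending $\kappa^{-1}(0)$ to $0$. The maps $\kappa_n\circ R\circ\kappa_n^{-1}$ are smooth, fix $0$, have trivial $q$-th power and converge uniformly to $g$. Since $\e$ was arbitrary, the theorem follows.
\end{pf}

\section*{4. Braids defined by a map without fixed point}

A {\it braid} will be a loop in the space of ordered $r$-tuples of distinct points of $V$. Its coordinates are its {\it strands}. It is {\it trivial} if it is freely homotopic to a constant loop.

Let $\Phi$ satisfy the hypotheses of Lemma 2, and let $(\Phi_s)_{s\in[0,1]}$ be an isotopy of $\widetilde\D$ from the identity to $\Phi$. Suppose that $\sigma_1,\dots,\sigma_r$ are pairwise disjoint paths in $V$, with $\sigma_j$ joining a point $y_j$ to $\Phi(y_j)$. They define a braid $\beta(\sigma_1,\dots,\sigma_r)$: the $j$-th strand follows $s\mapsto\Phi_s(y_j)$ during the first half of the time, and comes back along $\sigma_j$ during the second half.

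A straight segment $[y,\Phi(y)]\subset V$ is a {\it translation segment} if all its shorter closed subsegments are free. Every segment $[x,\Phi(x)]\subset V$ contains one: among its subsegments of the form $[y,\Phi(y)]$, take a shortest.

\begin{stat}{Proposition 3}
If $\sigma_1,\dots,\sigma_r$ are pairwise disjoint translation segments, the braid $\beta(\sigma_1,\dots,\sigma_r)$ is trivial.
\end{stat}

We first find a strand that can be moved away from the others.

\begin{stat}{Lemma 3}
There is an index $j$ such that $\Lambda_j=\bigcup_{k\geq0}\Phi^k(\sigma_j)$ meets no $\sigma_l$ with $l\neq j$.
\end{stat}

\begin{pf}
Put $\sigma_j^\circ=\sigma_j\setminus\{\Phi(y_j)\}$, so that $\Lambda_j=\bigcup_{k\geq0}\Phi^k(\sigma_j^\circ)$. Suppose that $\Lambda_j$ meets $\sigma_l$, with $l\neq j$, and take the least $k$ such that $\Phi^k(\sigma_j^\circ)$ meets $\sigma_l$. Then $k\geq1$, and by minimality $\Phi^k(\sigma_j^\circ)$ does not contain $\Phi(y_l)$. So it meets $\sigma_l^\circ$.

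If the lemma fails, we therefore find a cycle of distinct indices $(j_i)_{i\in\Z/m\Z}$ and points $a_i,b_i\in\sigma_{j_i}^\circ$ such that $a_{i+1}$ is a positive iterate of $b_i$. The segments $[a_i,b_i]$, possibly reduced to points, are compact, free and pairwise disjoint. Small convex open neighborhoods of them contradict Franks' lemma.
\end{pf}

\begin{pf}[Proof of Proposition 3]
We use induction on $r$. The case $r=1$ holds because $V$ is simply connected. Let $j$ be given by Lemma 3. Extend the parametrization of $\sigma_j$ by $[0,1]$ to a path $\lambda:[0,+\infty)\to\Lambda_j$ such that $\lambda(v+1)=\Phi(\lambda(v))$. For every $v\geq0$, the path $\lambda|_{[v,v+1]}$ joins a point to its image and avoids the other $\sigma_l$. Letting $v$ go from $0$ to $k$, we see that $\sigma_j$ can be replaced by $\Phi^k(\sigma_j)$ without changing the free homotopy class of the braid.

By induction, the other $r-1$ strands form a trivial braid. A homotopy to a constant loop takes place in some rectangle $K=[-L,L]\times[1/L,1]$. Apply Lemma 2 to the compact set $\sigma_j\cup\bigcup_{s\in[0,1]}\Phi_s^{-1}(K)$. For $k$ large, it shows that the strand defined by $\Phi^k(\sigma_j)$ lies in $V\setminus K$, which is simply connected. We contract this strand in $V\setminus K$ and the others in $K$.
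\end{pf}

\section*{5. Proof of Proposition 2}

By Alexander's trick there is an isotopy of $\D$ from the identity to $f^q$ that fixes $0$. After adding full turns, we may assume that it lifts to an isotopy from the identity to $G$. Follow it by $(f_{st}^q)_{s\in[0,1]}$. We obtain an isotopy $I_t$ from the identity to $f_t^q$, depending continuously on $t$, whose lift $\widetilde I_t$ joins the identity to $G_t$.

\begin{stat}{Lemma 4}
The trajectories under $\widetilde I_\tau$ of distinct fixed points $x_1,\dots,x_r\in V$ of $G_\tau$ form a trivial braid.
\end{stat}

\begin{pf}
As $t\in\Omega$ tends to $\tau$, the segment $[x_j,G_t(x_j)]$ shrinks to $x_j$. Choose in it a translation segment $\sigma_j$ of $G_t$. For $t$ close to $\tau$ the $\sigma_j$ are pairwise disjoint, and the braid $\beta(\sigma_1,\dots,\sigma_r)$ defined with $\widetilde I_t$ is trivial by Proposition 3. These braids converge uniformly to the braid of the statement followed by a constant path, and so are eventually homotopic to it.
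\end{pf}

\begin{pf}[Proof of Proposition 2]
We deform $I_\tau$, keeping its ends fixed and staying among isotopies that fix $0$, so that it fixes the points of $P$ one after another. Suppose that we have reached an isotopy $J$ fixing a set $P'$, where $0\in P'\subset P$, and let $x\in P\setminus P'$. The trajectory of $x$ under $J$ is a loop $\gamma$ in $W=\D\setminus(P'\cup\S)$. The lift of $J$ still ends at $G_\tau$, so $\gamma$ lifts to a loop $\widetilde\gamma$ in $V\setminus\Pi^{-1}(P')$.

Choose $L$ such that $\widetilde\gamma$ lies in $\{|\theta|<L\}$ and no point above $P'$ satisfies $|\theta|=L$. Let $Q$ be the finite set of points above $P'$ with $|\theta|<L$. The loop $\widetilde\gamma$ and the constant strands at the points of $Q$ form a braid. It is trivial by Lemma 4, because the lift of $J$ is homotopic to $\widetilde I_\tau$. Now $\pi_1(V\setminus Q)$ injects into the pure braid group on $\#Q+1$ strands, by the Fadell--Neuwirth exact sequence \cite[Chapter 1]{Bi}. Hence $\widetilde\gamma$ is contractible in $V\setminus Q$. Retracting horizontally onto $\{|\theta|\leq L\}$, we see that it is contractible in $V\setminus\Pi^{-1}(P')$. So $\gamma$ is contractible in $W$.

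Evaluation at $x$ is a fibration from the group of homeomorphisms of $\D$ fixing $P'$ pointwise onto $W$ \cite[Section 4.2]{FaM}. A contraction of $\gamma$ thus lifts to a deformation of $J$, with fixed ends, into an isotopy that fixes $P'\cup\{x\}$. After finitely many steps all of $P$ is fixed.
\end{pf}

This completes the proof of Theorem 2, and so of Theorems 1 and 1'.

\section*{6. Appendix}

\begin{stat}{Theorem 3}
Theorem 2 holds for every irrational pseudo-rotation, without any differentiability assumption.
\end{stat}

Let $\mathcal L$ now consist of the lifts of all homeomorphisms of $\D$ that fix $0$ and preserve area and orientation. Only Lemmas 1 and 2 need new proofs. We will use the remark of Guillou and Le Roux that Franks' lemma remains true for free closed disks with pairwise disjoint interiors (see \cite[Proposition 2.5]{X}). A {\it band} is a set $Y=\R\times[c,1]$ with $0<c<1$.

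\begin{stat}{Lemma 5}
Suppose that $\Phi\in\mathcal L$ has no fixed point and decreases $\theta$ on the line $u=1$. For every band $Y$ there are $A,M>0$ such that $\theta$ increases by at most $A-n/M$ between a point of $Y$ and its $n$-th return to $Y$.
\end{stat}

\begin{pf}
Cut $\Pi(Y)$ into $M$ closed cells by a polar grid so fine that their lifts are free. Recurrent points are dense in $\D$, so we can slightly deform each side common to two cells to make it contain a point and one of its positive iterates. Choose lifts $C_1,\dots,C_M$ of the cells. Draw an arrow of weight $m$ from $i$ to $j$ whenever a positive iterate of $C_i$ meets $T^m(C_j)$. Adjacent cells are joined in both directions, so this graph is strongly connected.

By Franks' lemma no closed path has total weight $0$. An orbit on the line $u=1$ gives a closed path of negative weight. If there were one of positive weight, there would be closed paths of both signs at the same vertex, and a suitable concatenation would have weight $0$. So every closed path has weight at most $-1$.

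An orbit segment with $n$ returns gives a path of length $n$, whose weight differs from the increment of $\theta$ by a bounded amount. Close it with one of finitely many paths chosen in advance. The result splits into at least $n/M$ simple cycles, each of weight at most $-1$.
\end{pf}

\begin{pf}[Proof of Theorem 3]
Let $\alpha$ be the rotation number of $F$ on the line $u=1$, and let $Y$ be a band. For a rational number $a/b>\alpha$, with $b\geq1$, apply Lemma 5 to $F^b\circ T^{-a}$ and to a band containing $Y,F^{-1}(Y),\dots,F^{-b}(Y)$. It gives $\theta(F^n(z))-\theta(z)\leq na/b+O(1)$ on $Y\cap F^{-n}(Y)$. The symmetric estimate holds for $a/b<\alpha$. Hence (\ref{drift}) holds uniformly for $z\in Y\cap G^{-k}(Y)$.

For Lemma 1, take $Y\supset\widetilde B$ with $c<\mathrm{area}(B)-|q\alpha-p|$. As $\Pi$ is injective on $G^k(\widetilde B)$, the set $G^k(\widetilde B)\cap Y$ has area at least $\mathrm{area}(B)-c>|q\alpha-p|$. The original argument applies to these sets.

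For Lemma 2, assume by symmetry that $q\alpha<p$. Take $Y\supset K$ such that $\Phi=G$ outside $Y$, and consider the orbit segments of $\Phi$ from $K$ to $K$. Lemma 5 bounds their number of visits to $Y$. Applied before and after a given visit, it also bounds $|\theta|$ at that visit. If $z$ and $\Phi^l(z)$ are consecutive visits, then $\Phi^l(z)=G^{l-1}(\Phi(z))$, so (\ref{drift}) on a band containing $Y\cup\Phi(Y)$ bounds $l$. These orbit segments therefore have bounded length.
\end{pf}

\end{document}
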